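\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\spbp}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\ep}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\numberwithin{equation}{section}
\usepackage{hyperref}
\begin{document}
\title{The Calabi conjecture for balanced metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that on a compact complex manifold of dimension at least three, the form-type Calabi-Yau equation has a smooth solution whenever it has a subsolution. As a consequence, every balanced class contains a metric whose Chern-Ricci form is any given representative of the first Bott-Chern class. We reduce the problem to a chain of scalar equations of Monge-Amp\`ere type with a large coefficient of mixed sign, which is controlled by the convexity of the level sets.
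\end{abstract}
\maketitle

\section{Introduction}\label{Introsec}
Let $X$ be a compact connected complex manifold of dimension $n$. A Hermitian metric $\omega_0$ on $X$ is \emph{balanced} if $d\omega_0^{n-1}=0$ \cite{Mich}. With the Hull-Strominger system in mind, Fu, Wang, and Wu \cite{FWW1} proposed to extend Yau's theorem \cite{Yau} to such metrics by means of the form-type Calabi-Yau equation
\begin{gather}
\omega^{n-1}=\omega_0^{n-1}+\spbp\psi,\qquad \omega^n=\mu .
\label{formtype}
\end{gather}
Here $\mu$ is a given smooth positive volume form, and the unknowns are a Hermitian metric $\omega$ and a real $(n-2,n-2)$-form $\psi$. If $\omega_0$ is balanced then so is $\omega$, and their $(n-1)$-th powers have the same Bott-Chern class.

The Chern-Ricci form $\Ric(\omega)=-\spbp\log\omega^n$ represents $2\pi c_1^{BC}(X)$. The Calabi conjecture for balanced metrics asserts that every representative is attained in every balanced class. Equivalently, \ref{formtype} should be solvable after $\mu$ is multiplied by a suitable positive constant. The problem is discussed in \cite{FWW1,TW,STW}, and the Ricci-flat case is Conjecture 4.1 of \cite{Tos}. When $n=2$ balanced metrics are K\"ahler, and the conjecture is Yau's theorem. For $n\geq3$, the following result came out of the solution of Gauduchon's conjecture.
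\begin{theorem}[Sz\'ekelyhidi-Tosatti-Weinkove \cite{STW}]
Suppose that $\omega_0$ is balanced and that $X$ also carries an astheno-K\"ahler metric $\alpha$, i.e., $\partial\bar\partial\alpha^{n-2}=0$. Then, after $\mu$ is multiplied by a positive constant, \ref{formtype} has a smooth solution of the form $\psi=u\alpha^{n-2}$.
\label{STWthm}
\end{theorem}
\begin{remark}
For K\"ahler $\alpha$ this is due to Tosatti and Weinkove \cite{TW}, and under a curvature assumption to Fu, Wang, and Wu \cite{FWW2}. The existence of $\alpha$ is a serious restriction. For example, non-K\"ahler Moishezon three-folds are balanced \cite{AB} but never astheno-K\"ahler \cite{Chiose}.
\end{remark}
George \cite{George} replaced the vanishing of $\spbp\alpha^{n-2}$ by a sign condition, and Giusti and Spotti \cite{GS} obtained Chern-Ricci flat balanced metrics on certain resolutions by gluing. As far as we know, all earlier existence results need some additional structure on $X$. Our main theorem needs none.
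\begin{theorem}
Let $(X,\omega_0)$ be a compact connected Hermitian manifold of dimension $n\geq3$. Equation \ref{formtype} has a smooth solution for every smooth volume form $\mu$ with $0<\mu\leq\omega_0^n$.
\label{maintheorem}
\end{theorem}
\begin{corollary}
Let $\omega_0$ be balanced and $n\geq 3$.
\begin{enumerate}
\item For every smooth real form $\rho\in2\pi c_1^{BC}(X)$ there is a balanced metric $\omega$ with $[\omega^{n-1}]_{BC}=[\omega_0^{n-1}]_{BC}$ and $\Ric(\omega)=\rho$.
\item If $\omega_0$ is K\"ahler, then \ref{formtype} is solvable if and only if $\int_X\mu\leq\int_X\omega_0^n$.
\end{enumerate}
\label{maincor}
\end{corollary}
The first part is the conjecture. It produces Chern-Ricci flat balanced metrics on all manifolds of Fujiki's class with $c_1^{BC}=0$, since these are balanced \cite{AB}. It does the same on the balanced Calabi-Yau three-folds diffeomorphic to $\#_k(S^3\times S^3)$, $k\geq2$, of Fu, Li, and Yau \cite{FLY}. The second part shows that some upper bound on $\mu$ is needed in Theorem \ref{maintheorem}.

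The proof uses only the shape of the level set of the determinant, so we carry it out for a class of equations. Let $E=\Lambda^{p,p}_{\mathbb R}T^*X$. We call $A=(\sqrt{-1})^{p^2}\sum A_{I\bar J}dz^I\wedge d\bar z^J\in E$ \emph{positive} (respectively, \emph{semipositive}) if the Hermitian matrix $(A_{I\bar J})$ is positive definite (respectively, semidefinite). For a function $F$ on an open subset of $E$, we write $F'_A$ and $F''_A$ for its derivatives along the fibre at $A$.

An open set $\cC\subset E$ is \emph{admissible} if each fibre $\cC_x$ is convex, non-empty, and different from $E_x$, and if in a neighbourhood of $\partial\cC$ we have $\cC=\{F>0\}$ for a smooth function $F$ such that, at every $A\in\partial\cC$,
\begin{align}
F'_A(B)&>0 \quad\text{for all semipositive } B\neq0, \label{ellipticity}\\
F''_A(B,B)&<0\quad\text{for all } B\neq0 \text{ with } F'_A(B)=0. \label{levelconvex}
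\end{align}
A \emph{subsolution} is a smooth section of $\overline{\cC}$, and a \emph{solution} is a smooth section of $\partial\cC$.
\begin{theorem}
Let $2\leq p\leq n-1$, let $\cC\subset E$ be admissible, and let $\Psi_0$ be a subsolution. Then there is a smooth real $(p-1,p-1)$-form $\psi$, as small as we please in $C^1$, such that $\Psi_0+\spbp\psi$ is a solution.
\label{generaltheorem}
\end{theorem}
Our strategy has a parallel in Pingali's work \cite{Pin} on the deformed Hermitian Yang-Mills equation. He treats it as a Monge-Amp\`ere type equation with a coefficient of the wrong sign that is not small. He observes that the inequalities one needs hold on the level set, and he follows a path of equations along which they persist (see also \cite{Yuan,Lin}). Condition \ref{levelconvex} is the strict form of the convexity used there.

In our problem, the substitution $\psi=u\eta$, with $\eta$ a positive form, leads to a scalar elliptic equation containing the term $u\spbp\eta$. Earlier work arranged for the coefficient $\spbp\eta$ to vanish or to have a sign. We instead add a large indefinite term to it, by letting $\eta$ oscillate in step with the solution. This term is a multiple of a vector that points from the inside of a convex level set to the level set itself. Its contribution to the linearised equation therefore has the good sign, and the linearisation is invertible.

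The oscillations are corrugations in the sense of Nash \cite{Nash} and Gromov \cite{Gromov}. On flat tori, explicit non-K\"ahler solutions of smaller volume had already been found in \cite{FWW1}. We need only finitely many corrugations, because their errors can be removed by solving elliptic equations, and this is why the solution is smooth.

Section \ref{setupsec} sets up the chain of equations and finds a starting point for it. In Section \ref{opensec} we construct approximate solutions by a two-scale expansion, as in homogenisation theory \cite{BLP}, and prove openness along a continuity path issuing from them. Section \ref{estimatesec} contains the \emph{a priori} estimates and the proofs of the results above.

Our solutions are not unique, and $\psi$ is not a multiple of a form fixed in advance. In particular, we make no claim about the scalar equation obtained by insisting that $\psi=u\omega_0^{n-2}$.

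\section{Method of continuity - Set-up and starting point}\label{setupsec}
From now on $2\leq p\leq n-1$ and $\cC$ is admissible. Forms are real and smooth unless we say otherwise. We first place $\partial\cC$ in a family of convex level sets by translating it. This device is well known; a recent account is in \cite{Del}.
\begin{lemma}
There is a smooth function $G:E\to\mathbb R$, concave on each fibre, with $\cC=\{G>0\}$ and $\partial\cC=\{G=0\}$, which satisfies \ref{ellipticity} and \ref{levelconvex} at every $A\in E$. In particular, for $A$ and $\tilde A$ in the same fibre,
\begin{gather}
G'_A(A-\tilde A)\leq G(A)-G(\tilde A).
\label{chord}
\end{gather}
\label{Glemma}
\end{lemma}
\begin{proof}
Fix a positive $(p,p)$-form $P$. By \ref{ellipticity}, $\partial\cC\cap E_x$ is the boundary of $\cC_x$. The open convex set $\cC_x$ is the intersection of the half-spaces $\{F'_A(\,\cdot-A)>0\}$, $A\in\partial\cC_x$, so it is stable under adding semipositive forms. Hence for any $A\in E$, the set $\{s: A-sP\in\cC\}$ is an interval $(-\infty,G(A))$ with $G(A)$ finite. The function $G$ is concave on $E_x$ because $\cC_x$ is convex.

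Since $F'(P)>0$ on $\partial\cC$, the number $G(A)$ is the only $s$ with $A-sP\in\partial\cC$, and $G$ is smooth by the implicit function theorem. Differentiating $F(A-G(A)P)=0$ gives
$$G'_A=\frac{F'}{F'(P)},\qquad G''_A(B,B)=\frac{F''(B,B)}{F'(P)}\ \text{ if } G'_A(B)=0,$$
where the derivatives of $F$ are taken at $A-G(A)P$. Finally, \ref{chord} follows from concavity.
\end{proof}
For a $(p,p)$-form $\Psi$ and a positive $(p-1,p-1)$-form $\eta$, consider the operator
\begin{gather}
L_{\Psi,\eta}u=G'_\Psi\big(\spbp(u\eta)\big)
\label{defofL}
\end{gather}
on real functions. If $\zeta\neq0$ is a $(1,0)$-covector, then $\sqrt{-1}\zeta\wedge\bar\zeta\wedge\eta$ is semipositive and non-zero, as one sees by choosing coordinates with $\zeta=dz^1$. So the leading coefficients of $L_{\Psi,\eta}$ form a positive definite matrix. Its zeroth order coefficient is $L_{\Psi,\eta}1=G'_\Psi(\spbp\eta)$. We say that $\Psi$ is \emph{regular} if there is a positive $\eta$ with
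\begin{gather}
G'_\Psi(\spbp\eta)<0\quad\text{on } X.
\label{regular}
\end{gather}

We shall use the following consequence of the maximum principle and Schauder theory \cite[Chapters 3 and 6]{GT}. Let $L$ be a second order operator on $X$ with $C^{1/2}$ coefficients, whose leading coefficients are positive definite, and suppose that $L1\leq-c<0$. Then
\begin{gather}
\sup|u|\leq c^{-1}\sup|Lu|,\quad\text{and}\quad L:C^{2,1/2}(X)\to C^{1/2}(X)\text{ is an isomorphism.}
\label{lineartheory}
\end{gather}
If the coefficients and $Lu$ are smooth, then so is $u$.

\begin{lemma}
If $G(\Psi_0)\geq0$ and $G(\Psi_0)\not\equiv0$, then there are forms $\psi$, arbitrarily small in $C^1$, with $G(\Psi_0+\spbp\psi)>0$ on $X$.
\label{strictlemma}
\end{lemma}
\begin{proof}
Let $Z\neq X$ be the zero set of $G(\Psi_0)$, which we may assume to be non-empty. Fix a positive $\eta$ and let $L=L_{\Psi_0,\eta}$. We claim that $Lu>0$ on $Z$ for some smooth $u$. Otherwise the Hahn-Banach theorem gives a non-zero positive measure $\nu$, supported in $Z$, with $\int Lu\,d\nu=0$ for all $u$. Thus $L^*\nu=0$, and $\nu$ has a smooth density by elliptic regularity. This density is non-negative and vanishes off $Z$, so it is zero by the strong maximum principle. This contradiction proves the claim. Now
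$$G(\Psi_0+s\spbp(u\eta))=G(\Psi_0)+sLu+O(s^2)$$
is positive on $X$ for all small $s>0$.
\end{proof}

Next we describe the oscillations. Let $U$ be a coordinate ball, let $a\geq0$ be a smooth function with compact support $K\subset U$, and put
$$f=\mathrm{Re}\,z^1,\qquad \xi=\sqrt{-1}\partial f\wedge\bar\partial f .$$
A \emph{profile} is a form or function $w(x,\theta)$ on $X$, depending smoothly on $(x,\theta)\in X\times\mathbb R/2\pi\mathbb Z$, which is independent of $\theta$ for $x\notin K$. It is \emph{localised} if it vanishes for $x\notin K$. For $\ep>0$ we set $[w]_\ep(x)=w(x,f(x)/\ep)$. This is well defined and smooth on all of $X$. If $w$ is localised, the chain rule gives
\begin{gather}
\spbp\big(\ep^2[w]_\ep\big)=[D_\ep w]_\ep,\label{chainrule}\\
D_\ep w:=\xi\wedge w_{\theta\theta}+\ep\sqrt{-1}\big(\partial f\wedge\bar\partial w_\theta-\bar\partial f\wedge\partial w_\theta\big)+\ep^2\spbp w,\nonumber
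\end{gather}
where in the second line $\partial$ and $\bar\partial$ act with $\theta$ held fixed.
\begin{lemma}
For every $(p,p)$-form $\Psi$ there is a profile $\beta$ of bidegree $(p-1,p-1)$, vanishing wherever $a$ does, such that $B=\xi\wedge\beta_{\theta\theta}$ satisfies
\begin{gather}
G(\Psi+B)=G(\Psi)-a^2,\qquad G'_{\Psi+B}(B)\leq-a^2
\label{loop}
\end{gather}
for all $(x,\theta)$.
\label{looplemma}
\end{lemma}
\begin{proof}
We work over $U$. The space $\xi\wedge\Lambda^{p-1,p-1}_{\mathbb R}$ has dimension $\binom{n-1}{p-1}^2\geq4$. (This is where the restriction on $p$ is used.) Choose constant coefficient forms $\gamma_0,\hat\gamma_1,\hat\gamma_2$, with $\gamma_0$ positive, whose products with $\xi$ are linearly independent. Put
$$\gamma_i=\hat\gamma_i-\frac{G'_\Psi(\xi\wedge\hat\gamma_i)}{G'_\Psi(\xi\wedge\gamma_0)}\gamma_0\quad(i=1,2),\qquad \gamma(\phi)=\gamma_1\cos\phi+\gamma_2\sin\phi .$$
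Then $\xi\wedge\gamma(\phi)$ is a non-zero element of $\ker G'_\Psi$. By Lemma \ref{Glemma}, the function
$$g(x,\phi,r)=G(\Psi)-G\big(\Psi+r\,\xi\wedge\gamma(\phi)\big)$$
is convex in $r\in\mathbb R$, and at $r=0$ it satisfies $g=g_r=0$ and $g_{rr}>0$. Therefore $g=r^2k$ with $k$ smooth and positive.

The map $r\mapsto r\sqrt k$ has derivative $\sqrt k>0$ at $r=0$ and $|g_r|/(2\sqrt g)>0$ elsewhere. It is onto $\mathbb R$, because $g\to\infty$ as $|r|\to\infty$. So its inverse is smooth in all the variables, and has the form $s\mapsto s\,\tilde\sigma(x,\phi,s)$ with $\tilde\sigma$ smooth and positive. Setting $\sigma(x,\phi)=\tilde\sigma(x,\phi,a(x))$, we obtain $g(x,\phi,a\sigma)=a^2$.

Now reparametrise the circle by
$$\theta=\kappa(x)\int_0^\phi\frac{d\phi'}{\sigma(x,\phi')},$$
where $\kappa(x)>0$ is chosen so that $\phi=2\pi$ corresponds to $\theta=2\pi$. Regard $b=a\sigma\gamma(\phi)$ as a smooth function of $(x,\theta)$. Then
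$$\int_0^{2\pi}b\,d\theta=a\kappa\int_0^{2\pi}\gamma(\phi)\,d\phi=0 .$$
Let $\beta$ be the periodic solution of $\beta_{\theta\theta}=b$ with mean zero in $\theta$, extended by zero outside $U$. The equality in \ref{loop} holds by construction, and the inequality follows from it and \ref{chord}.
\end{proof}
The next proposition provides the starting point.
\begin{proposition}
If $G(\Psi_0)>0$ on $X$, then there are forms $\psi$, arbitrarily small in $C^1$, such that $\Phi_0=\Psi_0+\spbp\psi$ is regular and $G(\Phi_0)>0$.
\label{startprop}
\end{proposition}
\begin{proof}
Write $g_0=G(\Psi_0)$. Fix a positive form $\eta_0$ so small in $C^2$ that
$$G(\Psi_0-\spbp\eta_0)>\tfrac34g_0 .$$
Choose smooth functions $\chi_1,\dots,\chi_J\geq0$, each compactly supported in a coordinate ball, with $\sum\chi_j^2=1$. Let $0<\delta<\frac14\min g_0$.

We define $\Psi_1,\dots,\Psi_J$ inductively. Apply Lemma \ref{looplemma} to $\Psi_{j-1}$ with $a=\chi_j\sqrt{g_0/2}$, and put $\psi_j=\ep^2[\beta]_\ep$ and $\Psi_j=\Psi_{j-1}+\spbp\psi_j$. By \ref{chainrule}, $\Psi_j=\Psi_{j-1}+[B]_\ep+O(\ep)$ uniformly on $X$. So we can choose $\ep$, depending on the previous steps, such that
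$$\Vert\psi_j\Vert_{C^1}\leq\frac\delta J,\qquad \Big|G(\Psi_j)-G(\Psi_{j-1})+\tfrac12\chi_j^2g_0\Big|\leq\frac\delta J .$$
Let $\psi=\sum\psi_j$, so that $\Phi_0=\Psi_J$. Then $\Vert\psi\Vert_{C^1}\leq\delta$ and $\frac14g_0<G(\Phi_0)<\frac34g_0$.

Since $\eta_0$ was fixed before $\delta$, the form $\eta=\eta_0+\psi$ is positive when $\delta$ is small. Moreover $\spbp\eta=\Phi_0-(\Psi_0-\spbp\eta_0)$, so \ref{chord} gives
$$G'_{\Phi_0}(\spbp\eta)\leq G(\Phi_0)-G(\Psi_0-\spbp\eta_0)<0 .$$
Thus $\Phi_0$ is regular.
\end{proof}
With $\chi_j$ as above, we shall move from $\Phi_0$ to $\partial\cC$ through the chain of equations
\begin{gather}
G(\Phi_j)=\Big(1-\sum_{i\leq j}\chi_i^2\Big)G(\Phi_0),\qquad j=0,1,\dots,J.
\label{chain}
\end{gather}
These are to be solved exactly, and regularity is the condition that is preserved along the way.
\begin{proposition}
Let $\Psi$ be regular, and let $a\geq0$ be smooth with compact support in a coordinate ball. Then there are forms $\psi$, arbitrarily small in $C^1$, such that $\Psi+\spbp\psi$ is regular and
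$$G(\Psi+\spbp\psi)=G(\Psi)-a^2 .$$
\label{stepprop}
\end{proposition}
The proof is given in the next two sections.

\section{Approximate solutions and openness}\label{opensec}
Fix $\Psi$ and $a$ as in Proposition \ref{stepprop}, a positive $\eta$ satisfying \ref{regular}, and $\beta,B$ as in Lemma \ref{looplemma}. Put
$$h=G(\Psi)-a^2,\qquad \ell=G'_{\Psi+B}.$$
Thus $\ell$ is a linear functional on $E_x$ depending on $(x,\theta)$, and it is independent of $\theta$ for $x\notin K$. In what follows, constants may depend on all of these data but never on $\ep$ or on the parameter $t$ introduced below.

Although $\ell(\spbp\eta)$ need not be negative, the sign can be restored by adding a large multiple of $B$. Note that $B$ is indefinite wherever it is non-zero, since $G'_\Psi(B)=0$.
\begin{lemma}
There are constants $M,c>0$ such that $\ell(\spbp\eta+MB)\leq-2c$ for all $(x,\theta)$.
\label{signlemma}
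\end{lemma}
\begin{proof}
Where $a=0$ we have $B=0$, and $\ell(\spbp\eta)<0$ by \ref{regular}. Hence $a$ has a positive lower bound on the compact set $\{\ell(\spbp\eta)\geq0\}$. It follows that $\ell(\spbp\eta)-Ma^2<0$ everywhere for large $M$. Now use \ref{loop} and compactness.
\end{proof}
The form $\Psi+\spbp(\ep^2[\beta]_\ep)$ solves $G=h$ up to an error of order $\ep$. The linear estimate of Section \ref{estimatesec} loses a factor $\ep^{-2}$, so we need an error much smaller than $\ep^4$.
\begin{lemma}
There are smooth functions $v_1,\dots,v_4$ on $X$ and localised profiles $w_1,\dots,w_4$ such that
\begin{gather}
A_\ep=\Psi+D_\ep\beta+\sum_{k=1}^4\ep^k\big(\spbp(v_k\eta)+D_\ep w_k\big)
\label{expansion}
\end{gather}
satisfies $G(A_\ep)=h+\ep^5R(x,\theta,\ep)$, where $R$ is smooth in all its variables, including at $\ep=0$.
\label{approxlemma}
\end{lemma}
\begin{proof}
For any choice of the $v_k$ and $w_k$, the function $G(A_\ep)-h$ is smooth in $(x,\theta,\ep)$ and independent of $\theta$ off $K$. It vanishes at $\ep=0$ by \ref{loop}, because $A_0=\Psi+B$. We remove its Taylor coefficients in $\ep$ one at a time.

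Suppose that the terms of index less than $k$ have been chosen so that, with the remaining terms set to zero, $G(A_\ep)=h+\ep^kr(x,\theta)+O(\ep^{k+1})$. Including the $k$-th term does not affect the lower coefficients, and it cancels $r$ precisely when
$$\ell\big(\spbp(v_k\eta)+\xi\wedge(w_k)_{\theta\theta}\big)=-r .$$
We look for a solution of the form $v_k=v$, $w_k=Mv\beta+s\eta$, where $s$ is a localised scalar profile. The equation becomes
\begin{gather}
T+q\,s_{\theta\theta}=0,\quad\text{where}\quad T=r+\ell\big(\spbp(v\eta)+MvB\big),\quad q=\ell(\xi\wedge\eta).
\label{cell}
\end{gather}
The function $q$ is defined and positive over $U$, and off $K$ the equation just says that $T=0$. Let
$$m=q^{-1}\Big/\int_0^{2\pi}q^{-1}d\theta .$$
Over $U\setminus K$ this equals $1/2\pi$, and we extend it to $X$ by the same constant. The averaged operator
$$\bar Lv=\int_0^{2\pi}m\,\ell\big(\spbp(v\eta)+MvB\big)\,d\theta$$
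has smooth coefficients on $X$, its leading coefficients are positive definite, and $\bar L1\leq-2c$ by Lemma \ref{signlemma}. By \ref{lineartheory} there is a smooth $v$ with $\bar Lv=-\int_0^{2\pi}mr\,d\theta$.

For this $v$ we have $\int_0^{2\pi}mT\,d\theta=0$. Off $K$ the function $T$ does not depend on $\theta$, so it vanishes there. Over $U$, the function $T/q$ has mean zero in $\theta$. Hence $s_{\theta\theta}=-T/q$ has a unique periodic solution with mean zero. It is a localised profile, and it solves \ref{cell}.
\end{proof}
Define
\begin{gather*}
\psi_\ep=\ep^2[\beta]_\ep+\sum_{k=1}^4\ep^k\big(v_k\eta+\ep^2[w_k]_\ep\big),\qquad \eta_\ep=\eta+M\ep^2[\beta]_\ep,\\
\Psi_\ep=\Psi+\spbp\psi_\ep,\qquad e_\ep=G(\Psi_\ep)-h .
\end{gather*}
By \ref{chainrule}, $\Psi_\ep=[A_\ep]_\ep$ and $e_\ep=\ep^5[R(\cdot,\cdot,\ep)]_\ep$. Moreover $\Vert\psi_\ep\Vert_{C^1}=O(\ep)$, and uniformly on $X$,
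\begin{gather}
\Psi_\ep=\Psi+[B]_\ep+O(\ep),\qquad \eta_\ep=\eta+O(\ep^2),\nonumber\\
\spbp\eta_\ep=\spbp\eta+M[B]_\ep+O(\ep).
\label{leading}
\end{gather}

We measure tensors in H\"older norms adapted to the wavelength. Using a fixed finite atlas, and writing $|\cdot|_{1/2}$ for the H\"older seminorm of exponent $\frac12$, set
$$\Vert H\Vert_\ep=\sup|H|+\ep^{1/2}|H|_{1/2},\qquad \Vert u\Vert_{2,\ep}=\sum_{j=0}^2\Vert\nabla^ju\Vert_\ep .$$
For fixed $\ep$ these are equivalent to the usual $C^{1/2}$ and $C^{2,1/2}$ norms. Uniformly in $0<\ep\leq1$, we have $\Vert H_1H_2\Vert_\ep\leq C\Vert H_1\Vert_\ep\Vert H_2\Vert_\ep$ and $\Vert H\Vert_\ep\leq C\sup(|H|+\ep|\nabla H|)$. Consequently
\begin{gather}
\Vert\Psi_\ep\Vert_\ep+\Vert\eta_\ep\Vert_{2,\ep}\leq C,\qquad \Vert e_\ep\Vert_\ep\leq C\ep^5,\qquad \Vert\spbp(u\eta_\ep)\Vert_\ep\leq C\Vert u\Vert_{2,\ep}.
\label{normbounds}
\end{gather}

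To remove the error $e_\ep$ we use the path of scalar equations
\begin{gather}
G\big(\Psi_\ep+\spbp(u\eta_\ep)\big)=h+(1-t)e_\ep,\qquad 0\leq t\leq1 .
\label{path}
\end{gather}
Let $S_\ep$ be the set of those $t$ for which \ref{path} has a solution $u\in C^{2,1/2}(X)$ with
\begin{gather}
\Vert u\Vert_{2,\ep}<\ep^{5/2}.
\label{small}
\end{gather}
Taking $u=0$ shows that $0\in S_\ep$.
\begin{lemma}
Let $\ep$ be sufficiently small, let $u$ satisfy \ref{small}, and put $\Phi=\Psi_\ep+\spbp(u\eta_\ep)$. Then $\eta_\ep$ is positive, $L_{\Phi,\eta_\ep}$ is elliptic with constants independent of $\ep$ and $u$, and
\begin{gather}
G'_\Phi(\spbp\eta_\ep)\leq-c .
\label{signpreserved}
\end{gather}
Furthermore, $S_\ep$ is open in $[0,1]$.
\label{openlemma}
\end{lemma}
\begin{proof}
By \ref{leading}, \ref{normbounds}, and \ref{small}, we have $\Phi=\Psi+[B]_\ep+O(\ep)$. So $\Phi$ takes values in a fixed compact subset of $E$, and $G'_\Phi=[\ell]_\ep+O(\ep)$. Since $\eta_\ep\to\eta$ uniformly, positivity and uniform ellipticity follow. Lemma \ref{signlemma} and \ref{leading} give $G'_\Phi(\spbp\eta_\ep)\leq-2c+O(\ep)$, which proves \ref{signpreserved}.

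The left-hand side of \ref{path} is a $C^1$ map from $C^{2,1/2}$ to $C^{1/2}$. Its derivative at $u$ is $L_{\Phi,\eta_\ep}$, which is an isomorphism by \ref{signpreserved} and \ref{lineartheory}. As \ref{small} is an open condition, the implicit function theorem shows that $S_\ep$ is open.
\end{proof}

\section{A priori estimates and conclusion of the proof}\label{estimatesec}
Write $L_\ep=L_{\Psi_\ep,\eta_\ep}$, and assume that $\ep$ is small enough for Lemma \ref{openlemma} to hold.
\begin{lemma}
Every $u\in C^{2,1/2}(X)$ satisfies $\Vert u\Vert_{2,\ep}\leq C\ep^{-2}\Vert L_\ep u\Vert_\ep$.
\label{linearlemma}
\end{lemma}
\begin{proof}
By \ref{signpreserved} and \ref{lineartheory}, $\sup|u|\leq c^{-1}\sup|L_\ep u|$. In real coordinates write $L_\ep=a^{ij}\partial_i\partial_j+b^i\partial_i+b^0$. The matrix $a^{ij}$ is uniformly positive, and \ref{normbounds} bounds all the coefficients in $\Vert\cdot\Vert_\ep$.

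Around any point $x_0$, substitute $x=x_0+\ep y$. On $\{|y|<2\}$ the operator $\ep^2L_\ep$ becomes $a^{ij}\partial_{y^i}\partial_{y^j}+\ep b^i\partial_{y^i}+\ep^2b^0$, whose coefficients are bounded in $C^{1/2}$ as functions of $y$. The interior Schauder estimate yields
$$\Vert u(x_0+\ep\,\cdot)\Vert_{C^{2,1/2}(|y|<1)}\leq C\big(\sup|u|+\ep^2\Vert L_\ep u\Vert_\ep\big)\leq C\Vert L_\ep u\Vert_\ep .$$
Returning to the variable $x$ costs at most a factor $\ep^{-2}$. This bounds $\sup|\nabla^ju|$ for $j\leq2$, as well as the weighted H\"older quotients for pairs of points less than $\ep$ apart. The quotients for the other pairs are controlled by the supremum norms.
\end{proof}
\begin{proposition}
If $u$ solves \ref{path} and satisfies \ref{small}, then $\Vert u\Vert_{2,\ep}\leq C_1\ep^3$, with $C_1$ independent of $t$ and $\ep$.
\label{aprioriprop}
\end{proposition}
\begin{proof}
Let $H=\spbp(u\eta_\ep)$, so that $\Vert H\Vert_\ep\leq C\ep^{5/2}$. Since $G(\Psi_\ep)=h+e_\ep$, Taylor's formula turns \ref{path} into
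$$L_\ep u=-te_\ep-\int_0^1(1-s)\,G''_{\Psi_\ep+sH}(H,H)\,ds .$$
The forms $\Psi_\ep+sH$ are bounded in $\Vert\cdot\Vert_\ep$. As $G$ is smooth, so are the tensors $G''_{\Psi_\ep+sH}$. Therefore $\Vert L_\ep u\Vert_\ep\leq C\ep^5+C\Vert H\Vert_\ep^2\leq C\ep^5$, and Lemma \ref{linearlemma} gives the result.
\end{proof}
\begin{proof}[Proof of Proposition \ref{stepprop}]
Take $\ep$ so small that also $C_1\ep^3<\ep^{5/2}$. Let $t_i\in S_\ep$ converge to $t$, with corresponding solutions $u_i$. By Proposition \ref{aprioriprop} and the Arzel\`a-Ascoli theorem, a subsequence converges in $C^2$ to a solution $u$ of \ref{path} at $t$, and $\Vert u\Vert_{2,\ep}\leq C_1\ep^3<\ep^{5/2}$. So $S_\ep$ is closed. It is also open and non-empty, and hence contains $1$.

The solution $u$ at $t=1$ is a $C^{2,1/2}$ solution of a scalar elliptic equation with smooth data, so it is smooth \cite[Lemma 17.16]{GT}. Put $\psi=\psi_\ep+u\eta_\ep$. Then $G(\Psi+\spbp\psi)=h$ and $\Vert\psi\Vert_{C^1}=O(\ep)$. The form $\Psi+\spbp\psi$ is regular by \ref{signpreserved}.
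\end{proof}
\begin{proof}[Proof of Theorem \ref{generaltheorem}]
We have $G(\Psi_0)\geq0$. If $G(\Psi_0)\equiv0$, take $\psi=0$. Otherwise Lemma \ref{strictlemma} and Proposition \ref{startprop} give a regular $\Phi_0$ with $G(\Phi_0)>0$. Apply Proposition \ref{stepprop} successively with $a=\chi_j\sqrt{G(\Phi_0)}$, $j=1,\dots,J$. This gives regular solutions $\Phi_j$ of \ref{chain}, and $G(\Phi_J)=0$. Each of these finitely many steps adds $\spbp$ of a smooth form that can be taken arbitrarily small in $C^1$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{maintheorem}]
Let $p=n-1$ and $\Psi_0=\omega_0^{n-1}$. The map $\omega\mapsto\omega^{n-1}$ is a diffeomorphism from the bundle of positive $(1,1)$-forms onto that of positive $(n-1,n-1)$-forms \cite{Mich}. Diagonalising $\omega$ with respect to $\omega_0$ shows that
$$\frac{\det(\omega^{n-1})}{\det\Psi_0}=\Big(\frac{\omega^n}{\omega_0^n}\Big)^{n-1},$$
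where $\det$ is the determinant of the coefficient matrix. For positive $A\in E$ define
$$F(A)=\log\frac{\det A}{\det\Psi_0}-(n-1)\log\frac{\mu}{\omega_0^n},$$
and let $\cC$ be the set of positive $A$ with $F(A)>0$. The closure of $\cC$ consists of positive forms. Since $F'_A(B)=\mathrm{tr}(A^{-1}B)$ and $F''_A(B,B)=-\mathrm{tr}(A^{-1}BA^{-1}B)$, the set $\cC$ is admissible. The hypothesis $\mu\leq\omega_0^n$ says that $\Psi_0$ is a subsolution. Theorem \ref{generaltheorem} gives a positive form $\Psi_0+\spbp\psi$ on which $F$ vanishes, and its $(n-1)$-th root $\omega$ solves \ref{formtype}.
\end{proof}
\begin{proof}[Proof of Corollary \ref{maincor}]
(1) Write $\rho=\Ric(\omega_0)-\spbp\varphi$ with $\varphi$ real and $\max\varphi\leq0$. Apply Theorem \ref{maintheorem} to $\mu=e^\varphi\omega_0^n$.

(2) Let $\lambda=\int_X\omega_0^n/\int_X\mu$. Yau's theorem \cite{Yau} gives a K\"ahler metric $\omega_1=\omega_0+\spbp\varphi$ with $\omega_1^n=\lambda\mu$, and $\omega_1^{n-1}-\omega_0^{n-1}$ is $\spbp$ of a real form. If $\lambda\geq1$, apply Theorem \ref{maintheorem} to $\omega_1$. Conversely, suppose that $\omega$ solves \ref{formtype}. The inequality of arithmetic and geometric means gives $\omega^{n-1}\wedge\omega_1\geq\lambda^{1/n}\mu$. By Stokes' theorem the left-hand side has integral $\int_X\omega_1^n=\lambda\int_X\mu$. Hence $\lambda\geq\lambda^{1/n}$, i.e., $\lambda\geq1$.
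\end{proof}
\begin{remark}
Theorem \ref{generaltheorem} also covers operators that are not concave, such as the form-type analogue of the equation in \cite{Pin}. Let $p=n-1$, let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $A$ with respect to $\omega_0^{n-1}$, and let $F=\sum\arctan\lambda_i-\hat\theta$ with $\frac{(n-2)\pi}2<\hat\theta<\frac{n\pi}2$. The fibres of $\{F>0\}$ are convex \cite{Yuan}, and \ref{ellipticity} is clear. At a diagonal $A$,
$$F''_A(B,B)=-\sum_{i,j}\frac{(\lambda_i+\lambda_j)|B_{i\bar j}|^2}{(1+\lambda_i^2)(1+\lambda_j^2)} .$$
On $\{F=0\}$ the angles $\mathrm{arccot}\,\lambda_i\in(0,\pi)$ add up to less than $\pi$. Hence $\lambda_i+\lambda_j>0$ for $i\neq j$, and if $\lambda_n<0$ then $\sum_{i<n}\lambda_i^{-1}<|\lambda_n|^{-1}$. By the Cauchy-Schwarz inequality, $\sum\lambda_it_i^2>0$ whenever $t\neq0$ and $\sum t_i=0$. Taking $t_i=B_{i\bar i}/(1+\lambda_i^2)$ gives \ref{levelconvex}.
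\end{remark}

\begin{thebibliography}{99}
\bibitem{AB} L. Alessandrini and G. Bassanelli, \emph{Modifications of compact balanced manifolds}, C. R. Acad. Sci. Paris S\'er. I Math. 320 (1995), 1517--1522.
\bibitem{BLP} A. Bensoussan, J.-L. Lions, and G. Papanicolaou, \emph{Asymptotic analysis for periodic structures}, North-Holland, 1978.
\bibitem{Chiose} I. Chiose, \emph{Obstructions to the existence of K\"ahler structures on compact complex manifolds}, Proc. Amer. Math. Soc. 142 (2014), 3561--3568.
\bibitem{Del} R. Delloque, \emph{On polynomial complex Hessian equations I: non-linear non-spectral elliptic Hessian equations on Riemannian manifolds}, arXiv:2610.06529.
\bibitem{FLY} J. Fu, J. Li, and S.-T. Yau, \emph{Balanced metrics on non-K\"ahler Calabi-Yau threefolds}, J. Differential Geom. 90 (2012), 81--129.
\bibitem{FWW1} J. Fu, Z. Wang, and D. Wu, \emph{Form-type Calabi-Yau equations}, Math. Res. Lett. 17 (2010), 887--903.
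\bibitem{FWW2} J. Fu, Z. Wang, and D. Wu, \emph{Form-type equations on K\"ahler manifolds of nonnegative orthogonal bisectional curvature}, Calc. Var. Partial Differential Equations 52 (2015), 327--344.
\bibitem{George} M. George, \emph{Volume forms on balanced manifolds and the Calabi-Yau equation}, arXiv preprint, 2024.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{GS} F. Giusti and C. Spotti, \emph{A K\"ummer construction for Chern-Ricci flat balanced manifolds}, Math. Z. 308 (2024).
\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{Lin} C.-M. Lin, \emph{On the convexity of general inverse $\sigma_k$ equations}, J. Funct. Anal. 285 (2023).
\bibitem{Mich} M. L. Michelsohn, \emph{On the existence of special metrics in complex geometry}, Acta Math. 149 (1982), 261--295.
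\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.
\bibitem{Pin} V. P. Pingali, \emph{The deformed Hermitian Yang-Mills equation on three-folds}, Anal. PDE 15 (2022), 921--935.
\bibitem{STW} G. Sz\'ekelyhidi, V. Tosatti, and B. Weinkove, \emph{Gauduchon metrics with prescribed volume form}, Acta Math. 219 (2017), 181--211.
\bibitem{Tos} V. Tosatti, \emph{Non-K\"ahler Calabi-Yau manifolds}, Contemp. Math. 644 (2015), 261--277.
\bibitem{TW} V. Tosatti and B. Weinkove, \emph{The Monge-Amp\`ere equation for $(n-1)$-plurisubharmonic functions on a compact K\"ahler manifold}, J. Amer. Math. Soc. 30 (2017), 311--346.
\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.
\bibitem{Yuan} Y. Yuan, \emph{Global solutions to special Lagrangian equations}, Proc. Amer. Math. Soc. 134 (2006), 1355--1358.
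\end{thebibliography}
\end{document}
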